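\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\euc}{\mathrm{e}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
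\theoremstyle{remark}
\newtheorem*{ques}{Question}

\begin{document}

\title{Desingularization of Einstein metrics in codimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Einstein orbifolds of dimension $n\geq5$ with a Kleinian singularity along a submanifold of codimension four. The curvature obstruction to desingularization, found by Biquard in dimension four, becomes a linear elliptic equation on the singular set for the periods of the bubbles.

We prove that every solution for which the bubbles are smooth comes from a family of Einstein metrics on the resolution of a tubular neighbourhood. This holds for all Kleinian groups over a piece of the singular set with boundary, and for $\Z_2$ also over a closed component. No nondegeneracy or holonomy assumption is made.

It follows that there is no local obstruction above dimension four: whatever its curvature, such an orbifold is locally a noncollapsed limit of smooth Einstein manifolds.
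\end{abstract}

\maketitle

Our subject is noncollapsed limits of Einstein metrics in dimension $n\geq5$. By the work of Cheeger and Naber \cite{CN15}, such a limit is smooth outside a set of codimension four, and the generic singular tangent cone is $\R^{n-4}\times\R^4/\Gamma$. The converse problem is to decide which singular Einstein metrics are limits. We consider it for orbifolds whose group $\Gamma$ is a finite subgroup of $\SU(2)$. These are the groups at infinity of Kronheimer's gravitational instantons \cite{Kro89}, the only known nonflat simply connected Ricci-flat ALE 4-manifolds.

In dimension four there is a pointwise obstruction. Biquard \cite{Biq13,Biq16} found that gluing an instanton at a singular point $p$ requires $\det\bR^+(p)=0$, where $\bR^+$ is the self-dual block of the curvature operator. He proved that the condition is sufficient for a $\Z_2$ singularity of a nondegenerate asymptotically hyperbolic orbifold. Ozuch \cite{Ozu22,Ozu24} derived the obstruction from Gromov--Hausdorff convergence alone when the bubbles are K\"ahler, and showed that closed spherical and hyperbolic 4-orbifolds with $\Z_2$ singularities are not limits. Yan \cite{Yan26} has proved that Eguchi--Hanson is the only bubble with a group of order two.

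In higher dimension, isolated singularities are obstructed in a similar way \cite{MV20,Yao26}. For singularities of codimension four, the published desingularizations that we know use special holonomy, as in \cite{JK21}. Our first result says that for them the pointwise obstruction disappears.

\begin{theo}\label{thm:local}
Let $(M_0,g_0)$ be an Einstein orbifold of dimension $n\geq5$, and let $p$ be a point with local model $\R^{n-4}\times\R^4/\Gamma$, where $\Gamma\subset\SU(2)$. Then a neighbourhood of $p$ is a noncollapsed limit of smooth Einstein manifolds with the same Einstein constant. The bubble at $p$ can be prescribed to be the product of $\R^{n-4}$ with any of Kronheimer's instantons with group $\Gamma$.
\end{theo}

For example, take a 4-orbifold with a Kleinian point where $\det\bR^+\neq0$. Its product with a surface of the same Einstein constant can be desingularized locally.

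What survives of the obstruction is global along the singular set. Write $\Ric_{g_0}=\Lambda g_0$ and $k=n-4$. Let $\Sigma$ be a compact connected $k$-dimensional submanifold, possibly with boundary, of the stratum with group $\Gamma$, and let $N$ be its normal bundle. We assume throughout that the structure group of $N$ reduces to the centralizer $\cG$ of $\Gamma$ in $\SO(4)$. This always holds locally; for $\Gamma=\Z_2$ it means that $N$ is oriented. The orientation is such that $\Gamma$ acts trivially on $\Lambda^+N$.

Let $\bR^+$ be the compression of the curvature operator of $g_0$ to $\Lambda^+N$, normalized to be the identity on the unit sphere. Define on sections of $\Lambda^+N$
\begin{equation}\label{eq:L}
L=\nabla^*\nabla-2(\bR^++\kappa),\qquad \kappa=\Lambda-\tr\bR^+ .
\end{equation}
The function $4\kappa$ is the sum of the sectional curvatures of the mixed planes in an orthonormal frame adapted to $T\Sigma\oplus N$.

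Let $X$ be the smooth manifold underlying the minimal resolution of $\R^4/\Gamma$, and $\fh=H^2(X,\R)$. The instantons $X_\zeta$ are parametrized by their periods $\zeta\in\fh\otimes\Lambda^+\R^4$. These must be \emph{regular}, that is, avoid finitely many subspaces of codimension three. For $\Gamma=\Z_2$ we have $\fh=\R$, and regular means nonzero. We let $L$ act on $\fh\otimes\Lambda^+N$, and call a section regular if all its values are.

\begin{theo}\label{thm:main}
Let $n\geq5$, and let $\zeta$ be a regular section of $\fh\otimes\Lambda^+N$, defined near $\Sigma$ in the singular stratum, such that
\[ L\zeta=0. \]
Assume that $\partial\Sigma\neq\emptyset$ or that $\Gamma=\Z_2$. Then there are a compact neighbourhood $\Omega$ of $\Sigma$ and, for small $\eps>0$, metrics $g_\eps$ on its resolution with $\Ric_{g_\eps}=\Lambda g_\eps$, such that as $\eps\to0$:
\begin{itemize}
\item $g_\eps$ converges to $(\Omega,g_0)$ in the Gromov--Hausdorff sense, with convergence of the volume, and in $C^2$ away from the singular set;
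\item over each point $y\in\Sigma$, the metrics $\eps^{-2}g_\eps$ converge to $\R^k\times X_{\zeta(y)}$.
\end{itemize}
\end{theo}

\begin{coro}\label{cor:56}
If $n=5$ or $6$ and $\partial\Sigma\neq\emptyset$, then a neighbourhood of $\Sigma$ is a noncollapsed limit of smooth Einstein manifolds.
\end{coro}

The round orbifold $S^n/\Z_2$, singular along $S^{n-4}$, gives an example with $\Sigma$ closed. Here $L=\nabla^*\nabla-2(n-3)$, and its kernel consists of triples of harmonic quadratic polynomials. For $n=5$ the section $(\cos2y,\sin2y,0)$ is regular, and for $n=7$ so is the Hopf map. In both cases a neighbourhood of the whole singular set can be desingularized.

The equation is also necessary for this kind of degeneration. We say that a family of metrics \emph{has profile $\zeta$} if it is close to the gluing of the instantons $X_{\zeta(y)}$, in the quantitative sense of Definition \ref{def:profile}. The families of Theorem \ref{thm:main} have this property.

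\begin{theo}\label{thm:necessary}
If a family of Einstein metrics with constant $\Lambda$ has profile $\zeta$, then $L\zeta=0$.
\end{theo}

When $\Sigma$ is a point, $\kappa=0$ and the equation reads $\bR^+\zeta=0$, which is Biquard's condition. When $\Sigma$ is closed and $\bR^++\kappa$ is negative definite, there is no profile, although Theorem \ref{thm:local} applies at every point.

The results have two limitations. The metrics that we construct live on a neighbourhood of the singular set; we obtain no closed or complete example. Moreover, Theorem \ref{thm:necessary} assumes closeness to a gluing, as does the corresponding statement in \cite{Biq13}.

\begin{ques}
Suppose that Einstein manifolds converge to an orbifold in the Gromov--Hausdorff sense, and that $\Sigma$ is a closed singular component with group $\Z_2$. Must $L$ have a nonzero solution for one of the orientations of $N$, possibly two-valued?
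\end{ques}

Several ingredients come from earlier work. Gluing a family of instantons with a well chosen horizontal distribution follows Joyce and Karigiannis \cite{JK21}. Solving modulo a fibrewise kernel, and then an equation on a submanifold of codimension four, is the scheme used by Brendle \cite{Bre03} for Yang--Mills fields. The use of the connection on $\Lambda^+$ to compute the obstruction comes from \cite{Biq16}, and the cancellation of an obstruction by boundary data from \cite{Biq13}. The Bianchi gauge is imposed as a boundary condition as in Anderson \cite{And08}; we complete it by conditions that make the problem coercive on convex domains.

\medskip
The plan is as follows. The two terms of $L$ are computed on an instanton in \S\ref{sec:inst} and \S\ref{sec:quad}. The glued metric is built in \S\ref{sec:approx}, the norms are defined in \S\ref{sec:spaces}, and the obstruction is identified in \S\ref{sec:obs}, where Theorem \ref{thm:necessary} is proved. The boundary value problem is studied in \S\ref{sec:bvp} and solved modulo obstructions in \S\ref{sec:modulo}. When $\Sigma$ is closed the orbifold itself must be deformed, which is done in \S\ref{sec:deform}. Theorem \ref{thm:main} is proved in \S\ref{sec:einstein}, and its consequences in \S\ref{sec:regular}.

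\section{The linearized equation on gravitational instantons}\label{sec:inst}

For a metric $g$, put
\[ B_gu=\delta_gu+\tfrac12d\tr_gu,\qquad P_g=\tfrac12\nabla^*\nabla-\mathring R,\qquad \cE(g)=\Ric_g-\Lambda g . \]
Then
\begin{equation}\label{eq:lin}
d_g\cE(u)=P_gu-\delta_g^*B_gu+\tfrac12\big(\cE(g)\circ u+u\circ\cE(g)\big).
\end{equation}
For a Ricci-flat metric, $B\delta^*=\frac12\nabla^*\nabla$ and $BP=\frac12\nabla^*\nabla B$.

Let $\euc$ be the Euclidean metric of $\R^4$, and $e_1,e_2,e_3$ its standard K\"ahler forms. Give $\fh=H^2(X,\R)=H^2_c(X,\R)$ the scalar product opposite to the intersection form.

Kronheimer's hyperk\"ahler quotient \cite{Kro89} gives a smooth fibration $\cX$ over the set of regular $\zeta=\sum\zeta_a\otimes e_a$. Its fibres $X_\zeta\simeq X$ carry hyperk\"ahler structures $(h,\omega_a,I_a)$ with $[\omega_a]=\zeta_a$. Their ends are identified with the end of $\R^4/\Gamma$, and there
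\begin{equation}\label{eq:asym}
h-\euc=O(r^{-4}),\qquad \omega_a-e_a=O(r^{-4}).
\end{equation}
In such estimates, a derivative on the instanton gains a factor $r^{-1}$ and a derivative in the parameters costs nothing. The group $\cG$ acts on the quotient construction, hence on $\cX$, compatibly with its actions on $\R^4$ and $\Lambda^+\R^4$.

Each class $v\in\fh$ has a unique $L^2$ harmonic representative $\eta_v$. It is anti-self-dual and $O(r^{-4})$, and $\|\eta_v\|_{L^2}=|v|$. For $\xi\in\fh\otimes\Lambda^+\R^4$ put
\[ o_\xi=\sum_a\eta_{\xi_a}(\cdot,I_a\cdot). \]
This tensor is trace-free and divergence-free, and
\begin{equation}\label{eq:gram}
\int_X\langle o_\xi,o_{\xi'}\rangle=2\langle\xi,\xi'\rangle .
\end{equation}
A trace-free symmetric tensor is a triple of anti-self-dual forms, on which $2P_h$ acts as the Hodge Laplacian. Hence $P_h$ is nonnegative, and the solutions of $P_hu=0$ with $u=O(r^{-\delta})$, $\delta>0$, are exactly the $o_\xi$; see \cite[\S1]{Biq13} and \cite{Biq16}.

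We consider smooth families of instantons on the fixed manifold $X$, satisfying \eqref{eq:asym} in a fixed chart at infinity. For $A$ in the Lie algebra of $\cG$, let $K_A$ be the vector field $x\mapsto Ax$.

\begin{lemm}\label{lem:horizontal}
Consider such a family, depending on a real parameter $y$, with periods $\zeta(y)$. There is a unique vector field $Z=-K_A+O(r^{-2})$ such that $S=\partial_yh+\cL_Zh$ satisfies $B_hS=0$. It is linear in $(\partial_yh,A)$ and smooth in the parameters, and
\[ S=o_{\nabla\zeta},\qquad \nabla\zeta=\partial_y\zeta+A\cdot\zeta. \]
\end{lemm}

\begin{proof}
After subtracting a cutoff of $-K_A$, we must solve $\nabla^*\nabla Y=f$ with $f=O(r^{-5})$. There is a unique decaying solution, and it is $O(r^{-2})$. The same holds for its derivatives in the parameters. The tensor $S$ decays and satisfies $P_hS=0$, so $S=o_\xi$ for some $\xi$.

Write $A\cdot e_b=\sum_aA_{ab}e_a$. The forms
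\[ \beta_b=\partial_y\omega_b+\cL_Z\omega_b-\sum_aA_{ab}\omega_a \]
are closed and decay, and $[\beta_b]=(\nabla\zeta)_b$. They are an infinitesimal variation of the hyperk\"ahler triple, and the induced variation of the metric is $S$. The trace-free part of this variation is $\sum\beta_b^-(\cdot,I_b\cdot)$, so $\beta_b^-=\eta_{\xi_b}$. Then $\beta_b^+$ is closed, and its coefficients in the frame $(\omega_a)$ are decaying harmonic functions. Thus $\beta_b^+=0$ and $\xi=\nabla\zeta$.
\end{proof}

\begin{lemm}\label{lem:adiabatic}
Let $A$ also depend on $y$, and put $D=\partial_y+\cL_Z$. Then
\[ \int_X\langle DS-S\circ S,o_\xi\rangle=2\langle\nabla\nabla\zeta,\xi\rangle . \]
\end{lemm}

\begin{proof}
Extend the family to the periods $\zeta(y)+\upsilon\xi$. Lemma \ref{lem:horizontal} gives $D_y,S_y$, and also, with $A=0$, $D_\upsilon$ and $S_\upsilon=o_\xi$. Both derivations preserve the volume form, since $\tr S=0$. Hence
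\[ \tilde DU=DU-\tfrac12(S\circ U+U\circ S) \]
is compatible with the $L^2$ product. The difference $\tilde D_yS_\upsilon-\tilde D_\upsilon S_y$ is the Lie derivative of $h$ along a vector field which is $O(r^{-2})$, so it is orthogonal to $S_y$. Using \eqref{eq:gram},
\begin{align*}
\int\langle\tilde D_yS_y,S_\upsilon\rangle
&=\partial_y\int\langle S_y,S_\upsilon\rangle-\tfrac12\partial_\upsilon\int|S_y|^2\\
&=2\partial_y\langle\nabla\zeta,\xi\rangle-2\langle\nabla\zeta,\nabla\xi\rangle
=2\langle\nabla\nabla\zeta,\xi\rangle.\qedhere
\end{align*}
\end{proof}

\section{Quadratic perturbations and the curvature term}\label{sec:quad}

Let $H$ be a $\Gamma$-invariant symmetric tensor on $\R^4$ with homogeneous quadratic coefficients. Write $\bR(H)$ for the curvature operator of $\euc+H$ at the origin. We do not assume that it is Einstein.

\begin{lemm}\label{lem:quad}
If $\tilde H$ is a tensor on $X_\zeta$ with $\tilde H=H+O(r^{-2})$, then
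\[ \lim_{R\to\infty}\int_{r\leq R}\langle d_h\Ric(\tilde H),o_\xi\rangle=-2\langle\bR^+(H)\zeta,\xi\rangle. \]
\end{lemm}

\begin{proof}
Up to a universal constant, the 2-forms $\bR(\omega_a)$ are the curvature forms of $\Lambda^+$ in the frame $(\omega_a)$. This frame is parallel for $h$. The first variation of $\bR(\omega_a)$ is therefore an exact form $d\mu_a$, with $\mu_a$ linear in $\nabla\tilde H$.

The trace-free Ricci tensor is the block of $\bR$ from $\Lambda^+$ to $\Lambda^-$. Writing $\eta_a=\eta_{\xi_a}$, this gives
\[ \langle d_h\Ric(\tilde H),o_\xi\rangle\vol=-2\sum_ad\mu_a\wedge\eta_a . \]
So we need the limit of $-2\sum\int_{r=R}\mu_a\wedge\eta_a$.

Put $\lambda_b=\frac12x\lrcorner e_b$. Up to an exact form and an error $O(r^{-3})$, neither of which contributes,
\[ \mu_a=\sum_b\bR^+(H)_{ab}\lambda_b+\tfrac12x\lrcorner\sigma_a, \]
where $\sigma_a$ is a constant anti-self-dual form.

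The last term contributes, up to $o(1)$, a multiple of $R^4m(R)$, where $m(R)$ is the mean of $\langle\sigma_a,\eta_a\rangle_\euc$ on the sphere of radius $R$. The Euclidean Laplacian of $\eta_a$ is $O(r^{-10})$. Thus $m''+3m'/R=O(R^{-10})$ and $m=O(R^{-4})$, which forces $m=O(R^{-8})$. This contribution tends to zero.

Finally, on the end $\omega_b$ has a primitive $\lambda_b+O(r^{-3})$. Subtracting from $\omega_b$ the differential of a cutoff of this primitive gives a compactly supported representative of $\zeta_b$. Since $\omega_b\wedge\eta_a=0$, Stokes' formula yields
\[ \lim_{R\to\infty}\int_{r=R}\lambda_b\wedge\eta_a=\langle\zeta_b,\xi_a\rangle.\qedhere \]
\end{proof}

\section{Construction of an approximate solution}\label{sec:approx}

The singular stratum is totally geodesic. Identify a tube around $\Sigma$ with a neighbourhood of the zero section of $N/\Gamma$ by the exponential map. In a local frame of $N$,
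\begin{equation}\label{eq:fermi}
g_0=G_0+b,\qquad G_0=\gamma+|dx+A_ix\,dy^i|^2,\qquad b=O(|x|^2).
\end{equation}
Here $\gamma$ is the metric of $\Sigma$ and $A$ is the normal connection.

Two parts of the quadratic term of $b$ will matter. Its restriction to the fibre is a tensor $H$ such that $\bR^+(H)=\bR^+$. Its tangential trace is $f(x)=-\sum_iR(\partial_i,x,x,\partial_i)$, the sum being over an orthonormal frame of $T\Sigma$. The Euclidean Laplacian $\sum\partial_a^2f$ equals $-8\kappa$.

Choose a smooth closed convex $\mathrm O(4)$-invariant domain $\mathcal C$ such that
\[ [0,\infty)\times\{|x|\leq1\}\subset\mathcal C\subset[0,\infty)\times\{|x|\leq2\}, \]
the second inclusion being an equality over $[1,\infty)$. For small $s>0$ put
\[ \Omega^s=\{(y,x):\ y\in\Sigma,\ (d(y,\partial\Sigma)/s,\,x/s)\in\mathcal C\}. \]
If $\Sigma$ is closed, this is the tube of radius $2s$. The radius $s$ will be fixed before $\eps$.

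A regular section $\zeta$ pulls $\cX$ back to a bundle over $\Sigma$ with fibres $X_{\zeta(y)}$. We identify its end with the end of $N/\Gamma$, multiplying the coordinate of the instanton by $\eps$. Let $M$ be the part of the bundle bounded by $\partial\Omega^s$. This is the resolution of $\Omega^s$.

We shall need to vary the periods without changing $M$. Choose a $\cG$-invariant connection on $\cX$ which is trivial in the charts at infinity. For a small section $z$, parallel transport along segments puts on the fibres of $M$ instanton metrics $h^z$ with periods $\zeta+z$.

For a small smooth section $\tilde z$, Lemma \ref{lem:horizontal} applied to $h^{\tilde z}$ and $A_i$ gives horizontal lifts $\partial_i+Z_i$. By uniqueness they define a connection on $M\to\Sigma$. Let $\theta^{\tilde z}$ be its vertical projection.

Fix a cutoff $\chi_1$ on the bundle of instantons, equal to $1$ near infinity and supported in the end. The glued metric is
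\begin{equation}\label{eq:glued}
g=\gamma+\eps^2h^z(\theta^{\tilde z},\theta^{\tilde z})+\chi_1b .
\end{equation}
The connection involves a derivative of the periods, which is why we define it from a smooth approximation $\tilde z$ of $z$.

We also allow $g_0$ to be replaced in \eqref{eq:glued} by a nearby Einstein metric $\bar g$, with the same constant, written in the form \eqref{eq:fermi} on the same Euclidean bundle $N$. Its operator \eqref{eq:L} is denoted by $\bar L$. Thus $g$ depends on $\eps$ and on parameters $\fp=(\bar g,\tilde z,z)$. We put
\begin{gather*}
|z|_*=\|z\|_{C^{1,1/2}}+\eps\|z\|_{C^{2,1/2}},\\
|\fp|=\|\bar g-g_0\|_{C^{10}}+\|\tilde z\|_{C^{10}}+|z-\tilde z|_* .
\end{gather*}
We always take $\eps$ and $|\fp|$ small. Unless stated otherwise, constants may depend on $g_0$, $\zeta$ and $s$, but not on $\eps$ or $\fp$.

\section{Function spaces}\label{sec:spaces}

The reference metric on $M$ is $G=\gamma+\eps^2h^0(\theta^0,\theta^0)$, built from $g_0$. Let $\rho$ be $\eps$ times a fixed positive function on the bundle of instantons, chosen so that $\rho=|x|$ near infinity. Put
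\[ t=\eps/\rho,\qquad w=\eps t^{1/2}. \]
The function $t$ is bounded, and $G$ has bounded geometry at the scale $\rho$, up to the boundary.

For a tensor $u$, let $[u]_l$ be the function
\[ [u]_l=\sum_{j\leq l}\rho^j\sup|\nabla^ju|+\rho^{l+1/2}[\nabla^lu]_{C^{1/2}}, \]
computed at each point on a ball whose radius is a small fixed multiple of $\rho$. On $M$, the notation $u=O(\phi)$ means $[u]_0\leq C\phi$. Our norms are
\[ \|u\|=\sup\frac{[u]_2}{w},\qquad \|f\|_0=\sup\frac{\rho^2[f]_0}{w}. \]
Note that $w\rho^{-2}=\eps^{-1}t^{5/2}$. Boundary data of order $j=0,1$ are measured by $\sup_{\partial M}\rho^j[\,\cdot\,]_{2-j}/w$. For sections over $\Sigma$ we use
\[ |\lambda|_\eps=\sup|\lambda|+\eps^{1/2}[\lambda]_{C^{1/2}}. \]

Let $u^V$ be the restriction of $u$ to the fibres. Let $\chi$ be a cutoff equal to $1$ for $\rho\leq s/2$ and to $0$ for $\rho\geq s$. Using the metric $h=h^z$ and its tensors $o_\xi$ on each fibre, define
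\[ \langle\pi u,\xi\rangle=\int_X\chi\,\langle\eps^{-2}u^V,o_\xi\rangle_h\vol_h,\qquad J\xi=\chi\,\eps^2o_\xi . \]
We extend $J\xi$ by zero on the horizontal space of $G$. The endomorphism $\pi J$ is symmetric and positive. Since $o_\xi=O(t^4)$, for every $\delta>0$ we have
\begin{equation}\label{eq:pi}
u=O(t^\delta)\ \Longrightarrow\ |\pi u|_\eps\leq C_\delta .
\end{equation}
In particular $|\pi u|_\eps\leq C\eps\sup[u]_0/w$. Also $J\lambda=O(t^{7/2}|\lambda|_\eps)$, so
\begin{equation}\label{eq:Jpi}
\|\eps^{-2}J\pi u\|_0\leq C\sup[u]_0/w .
\end{equation}

\begin{defi}\label{def:profile}
Metrics $g_\eps$ on $M$, defined for a sequence $\eps\to0$, \emph{have profile $\zeta$} if up to diffeomorphisms $g_\eps=g+u$, with $g$ given by \eqref{eq:glued} and $|\fp|+\|u\|\to0$.
\end{defi}

Such a family has the convergence properties listed in Theorem \ref{thm:main}, over the interior of $\Sigma$. The convergence away from $\Sigma$ and that of the rescalings are read off from \eqref{eq:glued}. On $\{\rho\leq\delta\}$, both $g_\eps$ and $g_0$ are within a factor $1+O(\delta^2)+o(1)$ of a Riemannian submersion over $(\Sigma,\gamma)$ with fibres of diameter $O(\delta)$. This gives the convergence of distances and volume.

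\section{Computation of the obstruction}\label{sec:obs}

\begin{prop}\label{prop:error}
The glued metric satisfies
\[ \|\cE(g)\|_0+\big|\pi\cE(g)-\bar L(\zeta+z)\big|_\eps\leq C\big(\eps+|z-\tilde z|_*\big). \]
\end{prop}

\begin{proof}
Put $z'=z-\tilde z$ and $m=\|z'\|_{C^{2,1/2}}$, and work in a local trivialization. Fix $y_0\in\Sigma$ and $p\in X$; this fixes $t$. Substitute $y=y_0+\sigma y'$ and $\eps=\sigma t$, and divide the metric by $\sigma^2$. The actual situation is $\sigma=\rho$.

On a ball of fixed radius around $(0,p)$, the rescaled metric has bounded geometry, and for constant $z'$ it is smooth in $\sigma$ down to $\sigma=0$. The rescaled error at $(0,p)$ is therefore a smooth function
\[ E(\sigma,\ z',\ \sigma\partial z',\ \sigma^2\partial^2z'), \]
affine in its last argument. For small $t$, by \eqref{eq:asym} and Lemma \ref{lem:horizontal}, the rescaled metric differs from the rescaling of $\bar g$ by $O(t^3)$, with all derivatives. Since $\cE(\bar g)=0$, the function $E$ and its derivatives are $O(t^3)$. We expand it in $\sigma$.

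At order zero the metric is a Ricci-flat product, and the error vanishes.

The first variation of the metric is odd under $y'\mapsto-y'$. So the error at order one has no vertical component at $y'=0$. If $z'=0$, the first variation is, up to an infinitesimal diffeomorphism, a multiple of $y'^iS_i$, where $S_i=o_{\nabla_i(\zeta+\tilde z)}$. This tensor is annihilated by $P$ and $B$, so the error at order one then vanishes altogether.

At order two, the second derivatives of $z'$ enter the vertical component through $-\frac12\gamma^{ij}\partial_i\partial_jz'\cdot\partial_zh$. Taylor's formula thus gives
\begin{align}
\cE(g)&=O\big(\rho^{-1}t^3|z'|_*+t^3(1+m)\big),\label{eq:E1}\\
\eps^{-2}\cE(g)^V&=T-\tfrac12\gamma^{ij}\partial_i\partial_jz'\cdot\partial_zh+O\big(t^3|z'|_*+\eps t^2(1+m)\big).\label{eq:E2}
\end{align}
Here $T=O(t^3)$ is the vertical term of order two for $z'=0$, and vertical tensors are measured with $h$. Estimate \eqref{eq:E1} gives the bound on $\|\cE(g)\|_0$.

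To compute $T$, use normal coordinates of $\gamma$ at $y_0$. The formula for the Ricci tensor of a Riemannian submersion \cite[9.36]{Bes87}, with $\tr S_i=0$, gives the contribution of the first two terms of \eqref{eq:glued}. The curvature of the connection only enters at order four. The tensor $b$ contributes linearly through its quadratic part, and its mixed components do not contribute, by parity. We get
\[ T=-\tfrac12\sum_i(D_iS_i-S_i\circ S_i)+d_h\Ric(\chi_1H)-\tfrac12\nabla d(\chi_1f)-\Lambda h . \]
In dimension four, $-\frac12\nabla d\phi$ and $d_h\Ric(\frac12\phi h)$ have the same trace-free part. Moreover $\bR^+(\frac12f\euc)=\kappa$. Lemmas \ref{lem:adiabatic} and \ref{lem:quad} therefore give
\[ \int_X\langle T,o_\xi\rangle=\langle\bar L(\zeta+\tilde z),\xi\rangle . \]
Inserting $\chi$ changes this by $O(\eps^3)$. Replacing $h^{\tilde z}$ by $h^z$ changes it by $O(|z'|_*)$.

By Lemma \ref{lem:horizontal}, $\partial_zh$ in the direction $\xi$ differs from $o_\xi$ by the Lie derivative along a decaying field. By \eqref{eq:gram}, the second term of \eqref{eq:E2} projects to $-\gamma^{ij}\partial_i\partial_jz'+O(\eps^4m)$, which is $\bar Lz'+O(|z'|_*)$. The remainder is handled by \eqref{eq:pi}.
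\end{proof}

\begin{prop}\label{prop:variation}
If $\|u\|\leq1$, then
\[ \Big|\pi\big(\cE(g+u)-\cE(g)\big)-\tfrac12\nabla^*\nabla\pi u\Big|_\eps+\big|\pi(\delta_{g+u}^*B_gu)\big|_\eps\leq C\|u\|. \]
\end{prop}

\begin{proof}
The nonlinear terms are $O(w^2\rho^{-2}\|u\|^2)=O(t^3\|u\|^2)$, and \eqref{eq:pi} applies to them.

Along the fibre over $y_0$, compare $g$ with the product of $\gamma$ and $\eps^2h^{z}(y_0)$. The difference and its first two derivatives are $O(\rho)$, $O(1)$ and $O(\rho^{-1})$. Replacing the linear operators by those of the product, and dropping $\Lambda u$, therefore costs $O(w\rho^{-1}\|u\|)=O(t^{3/2}\|u\|)$.

For the product, the vertical part of $\delta^*Bu$ is the image of a 1-form on the fibre by $\delta^*$, and
\[ (Pu)^V=P_{\eps^2h}u^V-\tfrac12\Delta_\gamma u^V,\qquad\Delta_\gamma=\dv_\gamma\nabla . \]
Integrate by parts on the fibre. Since $P_ho_\xi=0$ and $\delta_ho_\xi=0$, only derivatives of $\chi$ remain, and they contribute $O(\eps^{3/2}\|u\|)$.

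It remains to commute $\Delta_\gamma$ with the integral, and to replace $-\Delta_\gamma$ by $\nabla^*\nabla$. The errors are integrals against $O(t^4)$ of terms bounded by $|\partial_yu|$ and $(1+m)|u|$. As $\eps m\leq1$, these are $O(t^{1/2}\|u\|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:necessary}]
If $\cE(g+u)=0$, the two propositions show that $\bar L(\zeta+z)+\frac12\nabla^*\nabla\pi u$ tends to zero uniformly. Since $z$ and $\pi u$ tend to zero uniformly, $L\zeta=0$ in the sense of distributions.
\end{proof}

\section{A boundary value problem in Bianchi gauge}\label{sec:bvp}

Put
\[ c=\frac{4-n}2,\qquad\mu=\frac{n-6}{2(n+2)},\qquad\langle u,v\rangle_\mu=\langle u,v\rangle+\mu\tr u\tr v . \]
This scalar product is positive, because $1+n\mu=(n-2)^2/(2n+4)$. On a Riemannian manifold $(M,g)$ with boundary and outer normal $\nu$, define
\[ \cD_gu=c\,u|_{T\partial M}-u(\nu,\nu)\,g|_{T\partial M}. \]
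Since $c\neq0$, the condition $\cD_gu=0$ means that $u|_{T\partial M}=\psi_ug$ and $u(\nu,\nu)=c\psi_u$ for some function $\psi_u$. We write $a_u=u(\nu,\cdot)|_{T\partial M}$, and $\II$ for the second fundamental form, nonnegative on convex domains.

\begin{lemm}\label{lem:green}
If $\cD u=\cD v=0$ and $\beta=Bu$, then on the boundary
\begin{align*}
\langle\nabla_\nu u,v\rangle_\mu={}&(1-c)\big(\langle d\psi_u,a_v\rangle+\psi_v\dv a_u\big)-2\langle\beta,a_v\rangle+(1-c)\beta(\nu)\psi_v\\
&-2(\tr\II)\langle a_u,a_v\rangle-2\II(a_u,a_v)-(1-c)^2(\tr\II)\psi_u\psi_v .
\end{align*}
\end{lemm}

\begin{proof}
Let $q$ be $(\nabla_\nu u)(\nu,\nu)$ minus the tangential trace of $\nabla_\nu u$. The choice of $\mu$ gives
\[ \langle\nabla_\nu u,v\rangle_\mu=2\langle(\nabla_\nu u)(\nu,\cdot),a_v\rangle+\tfrac12(c-1)\psi_vq . \]
The normal and tangential parts of $\beta$ are
\begin{align*}
\beta(\nu)&=-\tfrac12q-\dv a_u-(c-1)(\tr\II)\psi_u,\\
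\beta^T&=-(\nabla_\nu u)(\nu,\cdot)+\tfrac12(c+n-3)d\psi_u-(\tr\II+\II)a_u .
\end{align*}
Substitute, using $c+n-3=1-c$.
\end{proof}

For $v=u$ the first term is a divergence on the boundary. This is the reason for the value of $c$.

\begin{lemm}\label{lem:liouville}
Let $Y$ be an instanton or $\R^4\setminus\{0\}$, and let $\rho$ be a positive function on $Y$ equal to $r$, near infinity in the first case and everywhere in the second. Let $v$ solve $Pv=0$ on $\R^k\times Y$, or on its half $\{y^1\geq0\}$ with boundary conditions $Bv=0$ and $\cD v=0$. Suppose that $|\nabla^jv|\leq C\rho^{-1/2-j}$ for $j\leq2$. If $Y$ is an instanton, suppose also that $v^V$ is orthogonal to the $o_\xi$ on each fibre. Then $v=0$.
\end{lemm}

\begin{proof}
Consider first the whole space. A harmonic function on $\R^k\times(\R^4\setminus\{0\})$ which is $O(|x|^{-\delta})$, with $0<\delta<2$, extends across $x=0$. It vanishes by the mean value property.

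For an instanton we use \cite[Lemma A.1]{Wal13}. It states that if $Y$ has bounded geometry and subexponential growth, and $\mathcal P$ is a nonnegative, formally self-adjoint, uniformly elliptic second order operator on $Y$ with bounded coefficients and derivatives, then bounded solutions of $(-\Delta_{\R^k}+\mathcal P)v=0$ are independent of $y$. The scalar and 1-form components of $v$ then vanish by the maximum principle. The component $v^V$ is some $o_\xi$, hence zero.

On the half space, split $v$ according to $\R_+\times(\R^{k-1}\times Y)$. The operator $P$ preserves $v_{11}$, the mixed part $a=v(\partial_1,\cdot)$, the tangential trace $(n-1)\psi$, and the tangential trace-free part. The last of these, the function $v_{11}-c\psi$, and the harmonic 1-form $Bv$ vanish on the boundary. By odd reflection and the first part, they vanish everywhere. The equation $Bv=0$ now reads
\[ \dv a=\tfrac12(n-1-c)\partial_1\psi,\qquad\partial_1a=\tfrac12(c+n-3)\,d^T\psi . \]
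Since $\psi$ is harmonic, these give $(n-2)\partial_1^2\psi=0$. As $\psi$ is bounded in $y^1$, it is independent of $y^1$, and so it is zero. The same then holds for $a$.
\end{proof}

Applied to exponential solutions on a Euclidean half space, the last computation shows that $(B,\cD)$ satisfies the complementing condition for $\nabla^*\nabla$. We may therefore use the Schauder and $L^p$ estimates of \cite{ADN64}.

On a compact manifold or orbifold, this problem has index zero. Indeed, Lemma \ref{lem:green} puts it in variational form on $\{u\in H^1:\cD u=0\}$. The first order boundary term is bounded on this space and skew-symmetric. So the Lax--Milgram theorem solves the problem for $\nabla^*\nabla+C$ with $C$ large. Ellipticity and the index persist if $\cD$ is defined by a metric which is $C^0$-close to the one defining $B$.

\begin{lemm}\label{lem:tube}
For small $s$, the operator $v\mapsto(P_{g_0}v,\ B_{g_0}v|_\partial,\ \cD_{G_0}v)$ is an isomorphism on $\Omega^s$. In H\"older norms at the scale $s$,
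\[ \|v\|_{C^{2,1/2}}\leq C\big(s^2\|Pv\|_{C^{0,1/2}}+s\|Bv\|_{C^{1,1/2}(\partial)}+\|\cD v\|_{C^{2,1/2}(\partial)}\big), \]
with $C$ independent of $s$.
\end{lemm}

\begin{proof}
It suffices to prove the estimate. If it fails along a sequence $s\to0$, rescale around a maximum point of $|v|$. In the limit we get a nonzero bounded solution of the homogeneous problem on one of the flat convex domains $\R^k\times\{|x|\leq2\}$ or $\R^{k-1}\times\mathcal C$.

A constant tensor with $\cD v=0$ on a slice of the cylindrical boundary is a multiple of the metric, and hence zero because $c\neq1$. By compactness on cells of bounded size, tensors with $\cD v=0$ satisfy
\[ \int\phi^2|v|^2+\int_\partial\phi^2|v|^2\leq C\int\phi^2|\nabla v|^2,\qquad\phi=e^{-\delta\sqrt{1+|y|^2}},\quad 0<\delta\leq1 . \]
Pair the equation with $\phi^2v$, using $\langle\ ,\ \rangle_\mu$ and Lemma \ref{lem:green}. The terms in $\II$ are nonpositive, and all the other terms contain $d\phi$. Thus $\int\phi^2|\nabla v|^2\leq C\delta\int\phi^2|\nabla v|^2$. Taking $\delta$ small gives $v=0$, a contradiction.
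\end{proof}

\begin{lemm}\label{lem:gauge}
Let $s$ be small and $\eps\ll s$. Let $\hat g$ be a $C^2$ metric on $M$ or on $\Omega^s$, within a factor $2$ of $G$ or of $G_0$. Suppose that $\cE(\hat g)+\delta^*_{\hat g}V=0$, where $V$ is a $C^1$ one-form with $|V|\leq1$ which vanishes on the boundary. Then $V=0$.
\end{lemm}

\begin{proof}
The Bianchi identity holds weakly for $C^2$ metrics. Testing it against $V$ gives
\[ \int|\nabla V|^2=\int\Ric(V,V)=\Lambda\int|V|^2-\int(\nabla V)(V,V). \]
Hardy's inequality on the fibres gives $\int|V|^2\leq Cs^2\int|\nabla V|^2$, with $C$ independent of $s$ and $\eps$. The right side is therefore at most $C(s+s^2|\Lambda|)\int|\nabla V|^2$.
\end{proof}

\section{Solving the equation modulo the obstructions}\label{sec:modulo}

Fix $s$ such that Lemmas \ref{lem:tube} and \ref{lem:gauge} hold. We consider on $M$ the system
\begin{equation}\label{eq:system}
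\begin{aligned}
&\cE(g+u)+\delta^*_{g+u}B_gu+\eps^{-2}J\pi u=0,\\
&B_gu=0\ \text{ and }\ \cD_Gu=0\quad\text{on }\partial M .
\end{aligned}
\end{equation}
The term $\eps^{-2}J\pi u$ removes the kernel of the instantons. It will be made to vanish later, by the choice of $\fp$.

\begin{prop}\label{prop:modulo}
If $\eps$ and $|\fp|$ are small, then \eqref{eq:system} has a unique solution with $\|u\|\leq1$, and
\[ \|u\|\leq C(\eps+|z-\tilde z|_*). \]
\end{prop}

\begin{proof}
Since $w\leq C\eps$, the nonlinear terms $Q$ satisfy
\[ \|Q(u)-Q(u')\|_0\leq C\eps(\|u\|+\|u'\|)\|u-u'\| . \]
By Proposition \ref{prop:error} and the contraction principle, it suffices to show that the linearization of \eqref{eq:system} has a uniformly bounded inverse. Its index is zero, since $J\pi$ is a compact perturbation. So we only need a uniform a priori estimate.

Suppose that $\eps\to0$, $|\fp|\to0$ and $\|u\|=1$, while the image of $u$ tends to zero, boundary data included. The local Schauder estimates, \eqref{eq:Jpi} and interpolation give points $q$ at which $|u|/w$ is bounded below. Divide $u$ by $w(q)$ and rescale the metric by $\rho(q)^{-2}$. A subsequence converges locally in $C^2$ to a nonzero tensor $v$, with $|\nabla^jv|\leq C\rho^{-1/2-j}$ for $j\leq2$. The term $\eps^{-2}J\pi u$ is $O(t\,w\rho^{-2})$, so it disappears in the limit if $t(q)\to0$. There are three cases.

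\begin{enumerate}
\item \emph{$\rho(q)$ is bounded below.} Then $v$ solves the homogeneous problem of Lemma \ref{lem:tube} on $\Omega^s\setminus\Sigma$. Cut it off at distance $\delta$ from $\Sigma$. The errors in the equation, and in the derivative of the Bianchi condition, are $O(\delta^{-5/2})$ on a set of volume $O(\delta^4)$. They tend to zero in $L^{3/2}$. The condition $\cD v=0$ is preserved. By elliptic regularity the problem is also injective on $W^{2,3/2}$, so the $L^{3/2}$ estimate gives $v=0$.

\item \emph{$\rho(q)\to0$ and $t(q)\to0$.} After lifting, $v$ lives on $\R^k\times(\R^4\setminus\{0\})$ or on its half. It vanishes by Lemma \ref{lem:liouville}.

\item \emph{$t(q)$ is bounded below.} Then $v$ lives on the product of $\R^k$, or of a half space, with an instanton. It solves $Pv+J\pi v=0$, where $\pi$ and $J$ now have no cutoff. Projecting gives
\[ -\tfrac12\Delta\pi v+2\pi v=0 . \]
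The section $\pi v$ is bounded. It vanishes on the boundary if there is one, because $v^V$ is pure trace there. Hence $\pi v=0$, and $v=0$ by Lemma \ref{lem:liouville}.
\end{enumerate}
Each case is a contradiction.
\end{proof}

\section{Deformations of the orbifold}\label{sec:deform}

Suppose in this section that $\Sigma$ is closed and $\Gamma=\Z_2$. Then $\cK=\ker L$ is nonzero, since it contains $\zeta$. We compensate for it by changing the curvature along $\Sigma$.

\begin{prop}\label{prop:deform}
For small $s$, there is a smooth family of Einstein orbifold metrics $g_\tau$ on $\Omega^s$, with constant $\Lambda$, parametrized by small $\tau\in\cK$ and equal to $g_0$ at $\tau=0$. They have the form \eqref{eq:fermi}, and their operators $L_\tau$ satisfy
\[ \dot L_\tau\zeta:=\frac d{d\upsilon}\Big|_{\upsilon=0}L_{\upsilon\tau}\zeta=-2\tau+O(s|\tau|), \]
with a constant independent of $s$.
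\end{prop}

\begin{proof}
Since $\zeta$ has no zero, we can choose trace-free symmetric endomorphisms $Q_\tau$ of $\Lambda^+N$, linear in $\tau$, such that $Q_\tau\zeta=\tau$. View $Q_\tau$ as a self-dual Weyl tensor on each normal space. Let $H_\tau$ be the quadratic term which it determines in normal coordinates, extended by zero on horizontal vectors.

On each Euclidean fibre, $H_\tau$ is harmonic, trace-free and divergence-free. In the norms of Lemma \ref{lem:tube}, it follows that $P_{g_0}H_\tau=O(s|\tau|)$ and $B_{g_0}H_\tau=O(s^2|\tau|)$.

By that lemma and the implicit function theorem, we can solve on $\Omega^{2s}$
\[ \cE(g_\tau)+\delta^*_{g_\tau}B_{g_0}g_\tau=0,\qquad B_{g_0}g_\tau|_\partial=0,\qquad\cD_{G_0}(g_\tau-g_0-H_\tau)=0 . \]
The solutions are Einstein by Lemma \ref{lem:gauge}. Their derivative at $\tau=0$ is $H_\tau+v$, where $v=O(s^3|\tau|)$ in $C^{2,1/2}$ at the scale $s$. In particular, the 2-jet of $v$ is $O(s|\tau|)$.

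The normal space is the $(-1)$-eigenspace of $\Gamma$, so it does not depend on $\tau$. Identify its metrics by the positive square root, and pull $g_\tau$ back to $\Omega^s$ by its normal exponential map.

The coefficients of $L$ depend only on the 2-jet of the metric along $\Sigma$. The tensor $H_\tau$ changes $\bR^+$ by $Q_\tau$, and leaves $\gamma$, the normal connection and $\kappa$ unchanged. This gives the formula.
\end{proof}

\section{Construction of the Einstein metrics}\label{sec:einstein}

We now prove Theorem \ref{thm:main}.

If $\partial\Sigma\neq\emptyset$, enlarge $\Sigma$ slightly. By unique continuation, each Dirichlet eigenvalue of $L$ strictly decreases as the domain grows. We may thus assume that the Dirichlet problem is invertible. In this case we put $\cK=0$, and require $z=0$ on $\partial\Sigma$. If $\Sigma$ is closed, we use the family of Proposition \ref{prop:deform}, and require $z\perp\cK$.

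Fix $s$ small. In both cases, the equation
\[ Lz+\dot L_\tau\zeta=\lambda \]
has a unique solution $(z,\tau)$, and
\[ \|z\|_{C^{1,3/4}}+|\tau|\leq C\sup|\lambda|,\qquad\|z\|_{C^{2,1/2}}\leq C\eps^{-1/2}|\lambda|_\eps . \]

Let $\tilde z$ be obtained from $z$ by extension across $\partial\Sigma$ and mollification at a scale $\ell$. This scale will be small but independent of $\eps$. Then
\[ \|z-\tilde z\|_{C^{1,1/2}}\leq C\ell^{1/4}\sup|\lambda|,\qquad\|\tilde z\|_{C^{10}}\leq C_\ell\sup|\lambda| . \]
Let $\lambda$ vary in
\[ \mathcal B=\{\lambda:|\lambda|_\eps\leq\eps^{3/4}\}, \]
which is convex, and compact for the $C^0$ topology. For fixed $\ell$, the parameters $\fp=(g_\tau,\tilde z,z)$ satisfy $|\fp|\to0$ uniformly as $\eps\to0$. For small $\eps$,
\[ |z-\tilde z|_*\leq C(\ell^{1/4}+\eps^{1/2})\eps^{3/4}, \]
with $C$ independent of $\ell$.

Let $u$ be the solution given by Proposition \ref{prop:modulo}. Applying $\pi$ to \eqref{eq:system}, we get
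\begin{equation}\label{eq:projected}
L_\tau(\zeta+z)+F+\tfrac12\nabla^*\nabla\pi u+\eps^{-2}(\pi J)\pi u=0,
\end{equation}
where
\[ F=\pi\big(\cE(g+u)+\delta^*_{g+u}B_gu\big)-L_\tau(\zeta+z)-\tfrac12\nabla^*\nabla\pi u . \]
Propositions \ref{prop:error}, \ref{prop:variation} and \ref{prop:modulo} give $|F|_\eps\leq C(\eps+|z-\tilde z|_*)$. Define
\[ \Phi(\lambda)=\lambda-L_\tau(\zeta+z)-F . \]
Since $L\zeta=0$,
\[ |\lambda-L_\tau(\zeta+z)|_\eps\leq C\big(|\tau|^2+|\tau|\,\|z\|_{C^{2,1/2}}\big)\leq C\eps . \]
Hence $|\Phi(\lambda)|_\eps\leq C(\ell^{1/4}\eps^{3/4}+\eps)$. Choosing first $\ell$ and then $\eps$ small, we obtain $\Phi(\mathcal B)\subset\mathcal B$.

The map $\Phi$ is continuous for the $C^0$ topology. Indeed, if $\lambda_j\to\lambda$ in $\mathcal B$, then $z_j\to z$ in $C^2$. Every subsequence of $(u_j)$ has a further subsequence converging in $C^2$, and the limit is $u$ by the uniqueness in Proposition \ref{prop:modulo}. By Schauder's theorem, $\Phi$ has a fixed point.

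At the fixed point, \eqref{eq:projected} becomes
\[ \tfrac12\nabla^*\nabla\pi u+\eps^{-2}(\pi J)\pi u=0 . \]
Over $\partial\Sigma$ we have $z=0$, and $\cD_Gu=0$ makes $u^V$ a multiple of $h^0$ on the support of $\chi$. Thus $\pi u=0$ on $\partial\Sigma$. Since $\pi J$ is positive, integration by parts gives $\pi u=0$ everywhere.

The metric $g_\eps=g+u$ now satisfies $\cE(g_\eps)+\delta^*_{g_\eps}V=0$, where $V=B_gu$ vanishes on the boundary and $|V|\leq C\|u\|$. By Lemma \ref{lem:gauge}, $V=0$. So $g_\eps$ is Einstein. It is of class $C^{2,1/2}$, hence analytic in interior harmonic coordinates \cite{DK81}.

Finally $|\fp|+\|u\|\to0$, so the family has profile $\zeta$. The convergence statements follow from \S\ref{sec:spaces}, with $\Omega=\Omega^s$. \qed

\section{Regular solutions of the obstruction equation}\label{sec:regular}

\begin{lemm}\label{lem:values}
If $\partial\Sigma\neq\emptyset$, there is a finite-dimensional space $\mathcal S$ of solutions of $L\zeta=0$, defined near $\Sigma$, whose values span the fibre of $\fh\otimes\Lambda^+N$ at every point of $\Sigma$.
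\end{lemm}

\begin{proof}
For $k=1$, the equation is a linear ordinary differential equation on an interval.

For $k\geq2$, choose a slightly larger connected domain $\Sigma'$ on which the Dirichlet problem is invertible. Suppose that a nonzero vector at $y\in\Sigma$ is orthogonal to the values of all the solutions on $\Sigma'$. By Green's formula, the Green section with this vector as its source has zero normal derivative on $\partial\Sigma'$. It also vanishes there. By unique continuation it vanishes on $\Sigma'\setminus\{y\}$, which is impossible. So the solutions span at each point, and finitely many suffice by compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Apply Lemma \ref{lem:values} to a ball around $p$ in the singular stratum. We obtain a solution with any prescribed regular value at $p$. It is regular near $p$, and Theorem \ref{thm:main} applies to a smaller ball.
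\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:56}]
The pairs $(y,\zeta)\in\Sigma\times\mathcal S$ for which $\zeta(y)$ is not regular form a finite union of submanifolds of dimension $k+\dim\mathcal S-3$. For $k\leq2$, their projection to $\mathcal S$ has measure zero. So a regular solution exists, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
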